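# Simplifying Heegaard diagrams of the 3–sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Heegaard diagram of $S^3$ with $n$ intersection points can be made standard by at most $2^{2^{O(n^3)}}$ handle slides, without stabilization. Consequently, a thickenable balanced presentation of the trivial group of length $\ell$ can be trivialized by at most $2^{2^{O(\ell^3)}}$ unstable Andrews–Curtis moves. This gives an explicit bound of the kind requested by Lackenby.

## 1 Introduction

This paper concerns the amount of work needed to simplify a Heegaard diagram of $S^3$. By Waldhausen's theorem [Wa], every such diagram can be made standard by handle slides and isotopies. The problem of finding the slides goes back to Whitehead [Wh1]. In genus two, a nonstandard diagram can always be simplified by a wave move [HOT], but this fails in higher genus [Mo].

Lackenby [La] recently studied the same problem in the language of group presentations. For thickenable balanced presentations of the trivial group, he gave an explicit bound on the number of *stable* Andrews–Curtis moves needed. He also deduced from Waldhausen's theorem that unstable moves suffice. This yields a bound that can be computed by exhaustive search, and he asked for a more explicit one.

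We prove three theorems. The terms are defined in Sections 2 and 7. The letter $c$ denotes a universal constant that may change from one statement to the next.

**Theorem 1.1.** *Suppose that a genus $g$ Heegaard splitting of $S^3$ has a polyhedral diagram of size $N$. Then its splitting surface contains a standard diagram of size at most $N^{c^{g^3}}$.*

**Theorem 1.2.** *A genus $g$ Heegaard diagram of $S^3$ with $n$ intersection points can be made standard by isotopies and at most $2^{2^{c(n^2+g^3)}}$ handle slides. Here $g\le n$.*

**Theorem 1.3.** *A thickenable balanced presentation of the trivial group of length $\ell$ can be converted into the standard presentation on the same generators by at most $2^{2^{c\ell^3}}$ Andrews–Curtis moves.*

Thickenability is needed in Theorem 1.3. Bridson [Br] and Lishak [Li] constructed trivializable balanced presentations for which the number of moves required eventually exceeds every fixed tower of exponentials in the length.

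The bound in Theorem 1.1 is polynomial in $N$ for each fixed genus. We do not obtain a singly exponential bound in Theorem 1.2, and we do not know whether one exists.

The plan is as follows. We embed the diagram linearly in $\mathbb R^3$, using a theorem of Mijatović [Mi]. We then carry out weak reductions [CG] and untelescope the splitting as Scharlemann and Thompson do [ST], but we record every stage by curves on the original surface. Each weak reduction is found by comparing the thick surfaces with horizontal planes. This adapts Rieck's proof of Waldhausen's theorem [Ri], which rests on the method of Rubinstein and Scharlemann [RS]. We show that each reduction costs only a polynomial increase in size, and that a reducing curve appears after at most $g^2/2$ reductions. The count uses an alternating sum of squares, similar to the width of Taylor and Tomova [TT].

## 2 Polyhedral diagrams

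We first fix our measure of size and describe the basic operations on curves. Throughout, $S^3=V\cup_\Sigma W$ is a Heegaard splitting of genus $g\ge1$. A *multicurve* is a finite union of disjoint simple closed curves. Its components may be parallel or separating.

**Definition 2.1.** A *$V$–meridian* is an essential simple closed curve in $\Sigma$ that is null-homotopic in $V$. By Dehn's lemma it bounds a disk in $V$. A *reducing curve* is both a $V$–meridian and a $W$–meridian.

A *cut system* for $V$ consists of $g$ disjoint $V$–meridians with connected complement. A *diagram* is a transverse pair $(\alpha,\beta)$ of cut systems for $V$ and $W$. It is *standard* if its curves can be numbered so that $|\alpha_i\cap\beta_j|=\delta_{ij}$. A *handle slide* replaces a curve of a cut system by its band sum with a parallel copy of another, along an arc whose interior misses the system.

Let $L_V$ and $L_W$ be the kernels of the maps from $H_1(\Sigma)$ to $H_1(V)$ and $H_1(W)$. Then $H_1(\Sigma)=L_V\oplus L_W$. Hence every reducing curve separates. Also, the algebraic intersection matrix of a diagram is unimodular, so that $|\alpha\cap\beta|\ge g$.

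For a multicurve $A$ in a closed orientable surface $X$, let $X/A$ be the result of cutting along $A$ and capping off with disks. We call these disks *scars*.

**Lemma 2.2.** *If two multicurves $A,A'$ have the same normal closure in the fundamental group of each component of $X$, then $X/A$ and $X/A'$ have the same number of components of each positive genus.*

*Proof.* For connected $X$, the quotient of $\pi_1(X)$ by $A$ is the free product of a free group and the fundamental groups of the components of $X/A$. Apply the uniqueness of free product decompositions. ∎

**Definition 2.3.** Write $S^3=\mathbb R^3\cup\{\infty\}$. A polyhedron in $\mathbb R^3$ has *size* at most $T$ if it is a union of at most $T$ straight simplices. A *polyhedral diagram of size $N$* is a diagram together with disjoint disks bounded by $\alpha$ in $V$ and by $\beta$ in $W$. We require that $\Sigma$ and these disks be subcomplexes of a linear complex in $\mathbb R^3$ with at most $N$ simplices.

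A construction is *polynomial* if, whenever the diagram and the other input have total size at most $T$, the output has size at most $T^c$. The following elementary constructions are polynomial, and we use them without comment.

1. Subdividing so that given polyhedra become subcomplexes, and taking regular neighborhoods.
2. Taking polynomially many disjoint parallel copies of arcs in a surface, or of surfaces in $\mathbb R^3$.
3. Joining points or boundary curves of a connected surface to a small disk by disjoint arcs. These arcs run parallel to a spanning tree.
4. Straightening a multicurve that meets the 1–skeleton of a triangulated surface polynomially many times.
5. Isotoping a multicurve off a disk, by replacing its arcs in the disk with arcs parallel to the boundary.

**Lemma 2.4.** *A diagram of $S^3$ with $n$ intersection points is homeomorphic to a polyhedral diagram of size at most $2^{2^{cn^2}}$.*

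*Proof.* Since $g\le n$, we can add $O(n)$ arcs to $\alpha\cup\beta$ so that all complementary regions are disks. After two barycentric subdivisions, $S^3$ has a triangulation with $t=O(n)$ tetrahedra in which the union $K$ of $\Sigma$ and the meridian disks is a subcomplex.

Mijatović's theorem [Mi] states that a triangulation of $S^3$ with $t$ tetrahedra can be converted into the double of a tetrahedron by at most $L=6\cdot10^6\,t^2\,2^{5\cdot10^4t^2}$ Pachner moves. Each move is realized by a homeomorphism that is linear on a fixed subdivision of the tetrahedra involved and is the identity elsewhere. It therefore multiplies the number of straight simplices needed to cover $K$ by at most a constant.

At the end, choose a small tetrahedron disjoint from $K$. The closure of its complement maps onto a tetrahedron in $\mathbb R^3$ by a homeomorphism with a bounded number of linear pieces. Thus $K$ embeds in $\mathbb R^3$ with size at most $c^Lt$. Triangulating it has polynomial cost. ∎

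From now on the splitting is given by a polyhedral diagram.

**Definition 2.5.** Let $A$ and $D$ be transverse multicurves of $V$–meridians. Choose a disjoint family of disks for each, with the two families transverse. The arcs of intersection cut the disk $\Delta_a$ bounded by $a\in A$ into polygons. We ignore circles of intersection.

Fix a base point on each curve of $D$. Replace every side of a polygon that lies in a disk of $D$ by an arc in $\Sigma$ parallel to $D$, with the same endpoints and avoiding the base point. These subarcs of $D$ are nested or disjoint, and we draw the outer ones closer to $D$. The boundaries of the polygons become disjoint simple closed curves. Discard those that are inessential in $\Sigma$. The resulting multicurve $A^D$ is obtained by *cutting $A$ along $D$*.

This construction is polynomial, whatever the sizes of the disks. It has three properties.

- **(C1)** $A^D$ is disjoint from $D$. The curves coming from $a$ lie in a small neighborhood of $a\cup D$.
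- **(C2)** These curves are null-homotopic in every submanifold of $V$ that contains this neighborhood, $\Delta_a$, and the disks of $D$.
- **(C3)** Conversely, $a$ is null-homotopic in the complex obtained from this neighborhood by attaching disks along $D$ and along the curves coming from $a$, including the discarded ones.

**Lemma 2.6.** *A multicurve $A$ of $V$–meridians bounds disjoint disks in $V\cap\mathbb R^3$ of polynomial size. The same holds for $W$.*

*Proof.* Take any disjoint disks bounded by $A$ and transverse to the given disks of $\alpha$. The arcs of intersection pair off the points of $A\cap\alpha$. Redraw these arcs as disjoint polygonal chords in the disks of $\alpha$. Together with $A$, the chords form disjoint simple closed curves on the boundary of the ball obtained by cutting $V$ along these disks.

Each curve bounds a subdisk of this sphere that avoids a fixed base point. Push the subdisks slightly into the ball, with outer ones pushed further. They fit together along the chords in the same pattern as the original polygons, and so form the required disks. ∎

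## 3 Staircases

We now describe an untelescoping of the splitting entirely in terms of curves on $\Sigma$.

**Definition 3.1.** A *staircase* is a sequence $(A_1,B_1,\dots,A_m,B_m)$ of polygonal multicurves, possibly empty, with the following properties.

1. The $A_i$ are mutually disjoint and consist of $V$–meridians. Their union has planar complement.
2. The $B_i$ are mutually disjoint and consist of $W$–meridians. Their union has planar complement.
3. $B_i\cap A_j=\emptyset$ whenever $i<j$.

Write $A_{>i}$ for $\bigcup_{j>i}A_j$, and similarly for other inequalities. The *thick* and *thin* surfaces are
$$S_i=\Sigma/(B_{<i}\cup A_{>i}),\qquad F_i=\Sigma/(B_{\le i}\cup A_{>i}).$$
Thus $F_{i-1}=S_i/A_i$ and $F_i=S_i/B_i$, and $F_0$ and $F_m$ are unions of spheres. A scar is an *$A$–scar* or a *$B$–scar* according to the curve that it caps. For a component $S$ of a thick or thin surface, let $\Sigma_S\subset\Sigma$ be the complement in $S$ of its scars.

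**Definition 3.2.** For a closed surface $X$, let $q(X)$ be the sum of the squares of the genera of its components. The *weight* of a staircase is
$$\Phi=\sum_{i=1}^m\big(q(S_i)-q(F_i)\big).$$

Surgery does not increase $q$, so $\Phi\ge0$.

**Definition 3.3.** A *mixed sphere* is a sphere component of some $F_i$ that contains both an $A$–scar and a $B$–scar.

**Lemma 3.4.** *If a staircase has a mixed sphere, then there is a reducing curve of polynomial size.*

*Proof.* Let $F$ be a mixed sphere. In $\Sigma_F$, join the boundaries of the $A$–scars by a tree. The frontier $r$ of a neighborhood of the resulting graph separates the $A$–scars from the $B$–scars. It cobounds a planar surface with $V$–meridians on one side and with $W$–meridians on the other. Hence it is null-homotopic in both handlebodies. A disk in $\Sigma$ bounded by $r$ would contain one of these meridians, so $r$ is essential. ∎

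**Definition 3.5.** A staircase is *reduced* if the following hold for every $i$.

1. All curves of $A_i$ and $B_i$ are essential in $S_i$.
2. Each component of $S_i$ contains curves of both $A_i$ and $B_i$, or of neither.

A component that contains curves of both is a *peak*.

**Lemma 3.6.** *By deleting curves and changing their indices, any staircase can be converted into one of the same weight that either has a mixed sphere or is reduced.*

*Proof.* We stop as soon as a mixed sphere appears.

Suppose that some curve of $A_i$ is inessential in $S_i$. Choose one, $a$, that bounds a disk in $S_i$ containing no other curve of $A_i$. This disk gives a sphere component of $F_{i-1}$ with an $A$–scar. So all scars in the disk are $A$–scars. Let $R\subset\Sigma$ be the disk with these scars removed.

Now delete $a$. The only surfaces affected are $S_j$ and $F_j$ with $j<i$. In each of them, every curve of $\partial R$ has been surgered. Thus the component adjacent to $a$ on the side of $R$ is a sphere, and it differs from the component on the other side of $a$. Deleting $a$ takes the connected sum of these two components. This changes no value of $q$, and we still have a staircase. Inessential curves of $B_i$ are treated in the same way.

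Next suppose that condition (1) holds, and that a component $S$ of $S_i$ contains curves of $A_i$ but none of $B_i$. Then $S$ has positive genus and is also a component of $F_i$, so $i<m$. Move the curves of $A_i$ in $S$ to $A_{i+1}$. They miss $B_i$, so this gives a staircase. Only $S_i$ and $F_i$ change, and they change by the same surgery on $S$. Hence $\Phi$ is unchanged. Symmetrically, if $S$ contains curves of $B_i$ but none of $A_i$, move them to $B_{i-1}$.

Each step deletes a curve, raises the indices of $A$–curves, or lowers the indices of $B$–curves. So the process ends. ∎

**Lemma 3.7.** *Let $g\ge2$. A reduced staircase without mixed spheres has a peak, and every peak has genus at least two.*

*Proof.* There is at least one curve, so there is a peak. No peak is a sphere. Suppose that a peak $S\subset S_i$ is a torus. Surgery along $A_i$ turns $S$ into spheres, each with an $A$–scar. Hence $S$ has no $B$–scars. Symmetrically, it has no $A$–scars. But then $S=\Sigma$, contrary to $g\ge2$. ∎

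## 4 Examples of staircases

Three examples indicate what the weight measures.

**Example 4.1.** The given diagram is a staircase with $m=1$, $A_1=\alpha$ and $B_1=\beta$. Its weight is $g^2$.

**Example 4.2.** Suppose that $g\ge2$ and that $\alpha_g$ misses $\beta_1$. Then $(\alpha\setminus\alpha_g,\ \beta_1,\ \alpha_g,\ \beta\setminus\beta_1)$ is a staircase. It has two thick surfaces of genus $g-1$, separated by a thin surface of genus $g-2$. Its weight is $g^2-2$.

**Example 4.3.** For a standard diagram, set $A_i=\alpha_i$ and $B_i=\beta_i$. All thick surfaces are tori and the weight is $g$. For $0<i<g$, the surface $F_i$ is a mixed sphere.

In general, the two disjoint curves needed in Example 4.2 do not belong to the given staircase. We find them in Section 5 and incorporate them in Section 6.

## 5 Level curves on the peaks

In this section $g\ge2$, and we fix a reduced staircase without mixed spheres. Our aim is to find a weak reduction of polynomial size on one of its peaks.

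We first realize the thick and thin surfaces in $S^3$. By Lemma 2.6, the $A$–curves bound disjoint disks in $V$ of polynomial size, and the $B$–curves bound such disks in $W$. Remove from $V$ thin neighborhoods of the disks of $A_{>i}$, and add thin neighborhoods of the disks of $B_{<i}$. The boundary of the result is a copy of $S_i$. Construct $F_i$ in the same way.

These submanifolds are nested in the order $F_0,S_1,F_1,\dots,S_m,F_m$. Enlarge them by small increasing amounts so that their boundaries become disjoint, and smooth them.

The surfaces cut $S^3$ into balls, bounded by components of $F_0$ and $F_m$, and into regions $C^-(S)$ and $C^+(S)$, one pair for each component $S$ of each $S_i$. Here $C^-(S)$ is $S\times I$ with 2–handles attached along the curves of $A_i$ in $S$. The region $C^+(S)$ is obtained likewise from $B_i$. The thin boundary components of each region are $\pi_1$–injective in it. If $S$ is not a peak, both regions are products.

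For each peak $S$, triangulate $\Sigma_S$ with polynomial size and transversely to $A_i$ and $B_i$. Let $G\subset S$ be the 1–skeleton. Its complementary regions in $S$ are triangles and scars. Let $z$ be a generic linear function on $\mathbb R^3$. A *level curve* on a surface is a component of a level set of $z$ that contains no critical point.

**Lemma 5.1.** *For each peak $S$ there is an isotopy $S^u$, $u\in[-1,1]$, in the interior of $C^-(S)\cup C^+(S)$, which passes through a small perturbation of $S$ and has the following properties.*

1. *$S^{-1}$ has a level curve isotopic to a curve of $A_i$, and $S^{1}$ has a level curve isotopic to a curve of $B_i$.*
2. *For every $u$, the image $G^u$ of $G$ meets every horizontal plane in polynomially many points.*
3. *For every $u$, the function $z|_{S^u}$ has finitely many critical points. Each critical level contains either one critical point, nondegenerate or of birth–death type, or two nondegenerate critical points.*

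*Proof.* Choose a curve $a$ of $A_i$ in $S$, and let $\Delta\subset C^-(S)$ be its polyhedral disk. Choose a small disk $\delta$ inside a face of $\Delta$. Join the points of $a\cap G$ to $\partial\delta$ by disjoint arcs in $\Delta$ of polynomial size.

Push $S$ across $\Delta\setminus\delta$ in two stages. First push along these arcs, which changes $G$ by finger moves. Then push across the regions between the arcs, keeping $G$ fixed. The curve $a$ is now the meridian of a short thin neck inside a small ball. Turn the neck within this ball so that its meridian is a level curve. This defines the isotopy for $u\le0$. For $u\ge0$, do the same with a curve of $B_i$.

At every time, $G^u$ is a smoothing of a polygonal graph with polynomially many segments. We round the corners so that the restrictions of $z$ to its edges form generic one-parameter families, with polynomially many critical points at each time. This gives (2), and it persists under sufficiently small $C^\infty$ perturbations. So does (1). By Cerf's theorem on generic one-parameter families of functions [Ce], an arbitrarily small perturbation gives (3). ∎

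**Lemma 5.2.** *Every $S^u$ has an essential level curve.*

*Proof.* Cut $S^u$ along one regular level between each two consecutive critical values. A piece containing a saddle has Euler characteristic at least $-2$ and at least two boundary components. It therefore has genus at most one. The other pieces are disks and annuli. If all the cutting curves were inessential, one piece would carry the whole genus of $S$. This contradicts Lemma 3.7. ∎

**Proposition 5.3.** *There is a peak $S$ and a pair of disjoint curves $D,E\subset\Sigma_S$ of polynomial size, both essential in $S$, such that $D$ is null-homotopic in $C^-(S)$ and $E$ is null-homotopic in $C^+(S)$.*

*Proof.* Extend the isotopy of each peak $S$ to an ambient isotopy supported in $C^-(S)\cup C^+(S)$. Call $u$ *low* if $S^u$ has an essential level curve that is null-homotopic in the image of $C^-(S)$. Define *high* using $C^+(S)$. Both conditions are open. By Lemma 5.1, $-1$ is low and $1$ is high.

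We claim that for some peak, some $u$ is both low and high. Suppose not. Then for each peak we can choose a value of $u$ that is neither. The supports of the isotopies have disjoint interiors, so we may move all peaks to these positions at once. Let $\mathcal F$ be the union of all thick and thin surfaces in their new positions.

By Lemma 5.2 and Sard's theorem, some horizontal plane $P$ is transverse to $\mathcal F$ and contains a curve that is essential in $\mathcal F$. Among such curves choose one, $\gamma$, that is innermost in $P$. Consider the component of $P\setminus\mathcal F$ just inside $\gamma$. Its other boundary curves are inessential in $\mathcal F$. So $\gamma$ is null-homotopic in the closure of the complementary region of $\mathcal F$ that contains this component.

It follows that $\gamma$ lies neither on a thin surface nor on the boundary of a product region. Hence it lies on a peak, and the chosen value of $u$ for that peak is low or high. This contradiction proves the claim.

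We thus have two level curves on one surface $S^u$, null-homotopic on opposite sides. They are disjoint or equal. If they are equal, replace one by a nearby level curve. Pull them back to $S$. By Lemma 5.1(2), they meet $G$ in polynomially many points. Isotope them off the scars and straighten them. ∎

## 6 How is the weight lowered?

Keep the hypotheses of Section 5, and let $S\subset S_i$, $D$ and $E$ be as in Proposition 5.3. The curves $D$ and $E$ need not yet be meridians of $V$ and $W$, since $S$ contains scars of both kinds. We correct this first.

Let $X_j$ be $\Sigma$ with an open neighborhood of $B_{<j}$ removed. Let $C_j\subset V$ be a regular neighborhood of the union of $X_j$ and the disks of $A_{\ge j}$. Thus $C_j\supset C_i$ for $j\le i$. Symmetrically, let $Y_j$ be $\Sigma$ with an open neighborhood of $A_{>j}$ removed. Let $C^*_j\subset W$ be a regular neighborhood of the union of $Y_j$ and the disks of $B_{\le j}$.

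**Lemma 6.1.** *After an isotopy of $D\cup E$ in $S$, the curves again lie in $\Sigma_S$ and have polynomial size, $D$ is null-homotopic in $C_i$, and $E$ is null-homotopic in $C_i^*$.*

*Proof.* Take a disk bounded by $D$ in $C^-(S)$, and cut it along the disks of $A_i$. The boundaries of the resulting polygons give disjoint simple closed curves $d_1,\dots,d_k$ in $F_{i-1}$. Each consists of arcs of $D$ and chords in the scars of $A_i$. Each is null-homotopic in $C^-(S)$, and hence in $F_{i-1}$.

Suppose that every $d_j$ bounds a disk in $F_{i-1}$ that misses the $B$–scars. Then these disks assemble to a null-homotopy of $D$ in $C_i$. We arrange for this to hold.

Let $F$ be a component of $S/A_i$. It has an $A$–scar, because $S$ is a peak. If $F$ is a sphere, it therefore has no $B$–scars, and nothing needs to be done. Otherwise each $d_j$ in $F$ bounds a unique disk, and the union of these disks has a complement of positive genus. Choose a small disk $O$ in this complement, disjoint from all scars and from $E$.

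Join each $B$–scar of $F$ to $O$ by an arc in $\Sigma_F$. Choose these arcs to be disjoint and of polynomial size. Now expand $O$ along the arcs until it contains the $B$–scars, carrying $D\cup E$ along. This pushes every strand that crosses an arc back along the arc and over the corresponding scar. It is a polynomial construction. The isotopy is supported away from $A_i$ and from the $A$–scars, so it can be performed in $S$ and it leaves the chords fixed. Afterwards the disks bounded by the $d_j$ miss the $B$–scars.

Now treat $E$ in the same way, with the roles of $A$ and $B$ exchanged. This second isotopy is supported away from the $B$–scars. It moves $D$ across $A$–scars of $S$, but their boundaries bound disks in $C_i$. So $D$ remains null-homotopic in $C_i$. ∎

In particular, $D$ is now a $V$–meridian and $E$ is a $W$–meridian. Choose a disk bounded by $D$ in $C_i$, and use it to cut $A_{\le i}$ along $D$. For $j\le i$, let $A'_j$ consist of the curves coming from $A_j$. Symmetrically, cut $B_{\ge i}$ along $E$ to obtain $B'_j$ for $j\ge i$.

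**Lemma 6.2.** *The sequence*
$$A'_1,B_1,\ \dots,\ A'_{i-1},B_{i-1},\quad A'_i,E,\quad D,B'_i,\quad A_{i+1},B'_{i+1},\ \dots,\ A_m,B'_m$$
*is a staircase of polynomial size. Its weight is*
$$\Phi+q(S/D)+q(S/E)-q(S/(D\cup E))-q(S).$$

*Proof.* The curves $D$ and $E$ miss each other, and both miss $B_{<i}\cup A_{>i}$. By (C1), $A'_j$ lies near $A_j\cup D$, so it misses $B_{<j}$. Symmetrically, $B'_j$ misses $A_{>j}$. The new $V$–meridians are mutually disjoint, as are the new $W$–meridians. Thus all disjointness conditions hold.

Fix $j\le i$. We claim that
$$A_{\ge j}\qquad\text{and}\qquad A'_j\cup\dots\cup A'_i\cup D\cup A_{>i}$$
have the same normal closure in each component of $X_j$. The disk of $D$ lies in $C_i\subset C_j$. So by (C2), every curve of the second multicurve is null-homotopic in $C_j$, which gives one inclusion. Property (C3) gives the other. The discarded curves do not matter here: a disk in $\Sigma$ contains no $B$–curve, so these curves are inessential in $X_j$.

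Apply Lemma 2.2 in $\Sigma/B_{<j}$ and, for $j>1$, in $\Sigma/B_{<j-1}$. It shows that the surfaces replacing $F_0,S_1,\dots,S_{i-1},F_{i-1}$ have the same positive genera as before. In particular, the new $V$–meridians have planar complement. The symmetric argument applies to $F_i,S_{i+1},\dots,F_m$.

Finally, $S_i$ is replaced by the two thick surfaces $S_i/D$ and $S_i/E$, with the thin surface $S_i/(D\cup E)$ between them. The other components of $S_i$ make no net contribution to the change in weight. ∎

**Lemma 6.3.** *The new weight is at most $\Phi-2$.*

*Proof.* Let $k$ be the genus of $S$. There are three cases.

**Case 1: Neither curve separates $S$.** Then $D\cup E$ does not separate $S$. For otherwise $[D]\pm[E]$ would lie in the span of $A_{>i}$ and $B_{<i}$ in $H_1(\Sigma)$. Projecting to $L_V$ would put $[D]$ in the span of $A_{>i}$. This is impossible, since some curve in $\Sigma_S$ meets $D$ once. So the change in weight is
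$$2(k-1)^2-(k-2)^2-k^2=-2.$$

**Case 2: Exactly one curve separates $S$.** Say that it is $D$. Let the side containing $E$ have genus $x$ and the other side genus $y\ge1$. The change in weight is
$$(x^2+y^2)+(k-1)^2-\big((x-1)^2+y^2\big)-k^2=-2y.$$

**Case 3: Both curves separate $S$.** Let the three pieces have genera $x,y,w$, with $y$ the genus of the middle piece. Then $x,w\ge1$, and the change in weight is
$$(y+w)^2+(x+y)^2-y^2-(x+y+w)^2=-2xw. \qquad ∎$$

## 7 Assembling the proofs

We now iterate the preceding constructions and translate the result into handle slides and Andrews–Curtis moves.

**Proposition 7.1.** *A polyhedral diagram of genus $g\ge2$ and size $N$ has a reducing curve of size at most $N^{c^{g^2}}$.*

*Proof.* Start with the staircase of Example 4.1, and apply Lemma 3.6. If there is a mixed sphere, apply Lemma 3.4 and stop. Otherwise apply Proposition 5.3 and Lemmas 6.1 and 6.2, and repeat. The weight starts at $g^2$ and is never negative. By Lemma 6.3, the process stops after at most $g^2/2$ rounds. Each round is polynomial. ∎

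*Proof of Theorem 1.1.* We first construct a multicurve $R$ of reducing curves whose complementary components have genus at most one. We bound its size by $N^{e(g)}$, using induction on $g$. For $g=1$, take $R$ to be empty and $e(1)=1$.

For $g\ge2$, let $r$ be the curve from Proposition 7.1. It cuts $\Sigma$ into surfaces $\Sigma^1,\Sigma^2$ of positive genus. By (C2), (C3) and Lemma 2.2, both $\alpha^r\cup r$ and $\beta^r\cup r$ have planar complement. By Lemma 2.6, they bound disjoint disks of polynomial size in $V$ and $W$, respectively.

Let $D_r\subset V$ and $E_r\subset W$ be the disks bounded by $r$. They cut $V$ and $W$ into handlebodies $V^1,V^2$ and $W^1,W^2$, and they form a sphere bounding two balls. The surface $\Sigma^1\cup D_r$ bounds $V^1$ on one side. On the other side it bounds the union of $W^1$ and a ball, glued along $E_r$. It is therefore a Heegaard surface of $S^3$ of smaller genus. Suitable curves of $\alpha^r$ and $\beta^r$ give it a polyhedral diagram of size at most $N^{c^{g^2+1}}$.

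By induction this surface contains a suitable multicurve $R^1$. Isotope $R^1$ off $D_r$. Its curves are then null-homotopic in both $V^1$ and $W^1$, so they are reducing curves on $\Sigma$. Construct $R^2$ in the same way, and set $R=r\cup R^1\cup R^2$. This gives
$$e(g)\le c^{g^2+2}\max_{h<g}e(h),$$
and hence $e(g)\le c^{3g^3}$.

All curves of $R$ separate, so exactly $g$ complementary components $Q_1,\dots,Q_g$ have genus one. Since $\alpha^R\cup R$ has planar complement, $\alpha^R$ contains a nonseparating curve $\alpha'_j$ in each $Q_j$. Choose $\beta'_j\subset Q_j$ from $\beta^R$ in the same way. Then $(\alpha',\beta')$ is a diagram with diagonal intersection matrix. So $\alpha'_j\cdot\beta'_j=\pm1$.

Cap $Q_j$ off to a torus, and remove innermost bigons by moving $\beta'_j$ across them. The boundaries of the caps are $W$–meridians, so $\beta'_j$ remains a $W$–meridian. Each move removes two intersection points and inserts one arc parallel to $\alpha'_j$. The total cost is therefore polynomial, and the resulting diagram is standard. ∎

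**Lemma 7.2.** *Two polygonal cut systems $\beta,\beta'$ for $W$ are related by isotopies and polynomially many handle slides. All intermediate systems and slide arcs have polynomial size. The same holds for $V$.*

*Proof.* Choose transverse disk systems and remove circles of intersection. If the curves meet, an outermost arc on the disks of $\beta'$ gives a subarc $\omega\subset\beta'$ with interior disjoint from $\beta$. Its ends lie on the same side of one curve $b$ of $\beta$. Surgery of $b$ along $\omega$ gives two meridians whose classes sum to $[b]$. One of them can replace $b$ in the cut system.

The new system can be pushed off the old one, and it has fewer intersections with $\beta'$. It is obtained by inserting one arc parallel to $\beta'$. So after polynomially many such steps, all of polynomial size, we reach a system disjoint from $\beta'$.

It remains to relate two disjoint cut systems. Cut $\Sigma$ along the first to obtain a planar surface. Let $b'$ be a curve of the second that is not parallel to a curve of the first. It is homologically independent of the curves that the two systems already share. Hence it separates the two copies of some unshared curve $b$.

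Slide $b$ over the other boundary curves on one side of $b'$, using arcs in the planar surface. After at most $2g$ slides, of polynomial size, $b$ has become $b'$. At most $g$ such replacements are needed. ∎

*Proof of Theorem 1.2.* By Lemma 2.4, we may assume that the diagram is polyhedral of size $N\le2^{2^{cn^2}}$. Theorem 1.1 gives a standard diagram $(\alpha',\beta')$ of size at most $N^{c^{g^3}}$. Apply Lemma 7.2 to $\alpha,\alpha'$ and to $\beta,\beta'$. ∎

A presentation $\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$ is *thickenable* if its 2–complex embeds piecewise linearly in a 3–manifold. Its *length* is the total length of its relators. We regard the relators as elements of the free group. The *Andrews–Curtis moves* replace $r_i$ by $r_i^{-1}$, by $r_ir_j$ with $j\ne i$, or by $x_j^{\pm1}r_ix_j^{\mp1}$. The *standard presentation* has $r_i=x_i$ for all $i$.

*Proof of Theorem 1.3.* The 2–complex of a balanced presentation of the trivial group is contractible. By Perelman's solution of the Poincaré conjecture [MT], its regular neighborhood is a 3–ball. Capping off gives a diagram $(\alpha,\beta)$ of $S^3$ with $\ell$ intersection points. The disks of $\alpha$ are dual to the generators, and the curves of $\beta$ spell the relators.

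Make the diagram polyhedral by Lemma 2.4, and take $(\alpha',\beta')$ from Theorem 1.1. All of these objects have size at most $T=2^{2^{c\ell^3}}$. It suffices to use polynomially many moves in $T$.

Apply Lemma 7.2 to $\beta$ and $\beta'$. Up to conjugacy, each slide replaces a relator $r_i$ by $r_i\,u\,r_j^{\pm1}u^{-1}$. The words involved are read off from intersections with $\alpha$, so they have polynomial length. Also, two conjugate words of total length $L$ are related by at most $L$ conjugations by generators and their inverses. Hence polynomially many moves give relators spelled by $\beta'$.

Choose based loops $y_1,\dots,y_g$ of polynomial size in $\Sigma$ such that $y_j$ meets $\alpha'$ exactly once, in $\alpha'_j$. These form a basis of $\pi_1(V)$. Since the diagram is standard, $\beta'_j$ is conjugate to $y_j^{\pm1}$. So polynomially many further moves give the relators $y_1,\dots,y_g$.

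Let $L$ be the total length of these relators. Whitehead's theorem [Wh2] states that a tuple of elements that is not shortest in its orbit under automorphisms of the free group can be shortened by a Whitehead automorphism. Hence the automorphism $x_j\mapsto y_j$ is a product of at most $L$ Whitehead automorphisms and a signed permutation. Each factor is a product of $O(g)$ elementary Nielsen automorphisms. Thus $(y_1,\dots,y_g)$ is carried to $(x_1,\dots,x_g)$ by $O(gL)$ elementary Nielsen moves. Each of these is a bounded product of Andrews–Curtis moves. ∎

The double exponential enters in two separate places: the linear embedding of Lemma 2.4, and the composition of $O(g^3)$ polynomial constructions in Theorem 1.1. A singly exponential bound by this method would require improving both.
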